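\documentclass[11pt,reqno]{amsart}
\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\A}{\mathbb A}
\newcommand{\Qbar}{\overline{\Q}}
\newcommand{\Ss}{\mathcal S}
\newcommand{\p}{\mathfrak p}
\newcommand{\n}{\mathfrak n}
\newcommand{\Nm}{\mathrm N}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\rd}{rd}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Frob}{Frob}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\NCM}{\mathbf{NCM}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{question}[thm]{Question}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
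\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newtheorem{example}{Example}

\begin{document}

\title{On the size of Galois orbits of Hilbert newforms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Hecke Galois orbits, Hilbert modular forms, coefficient fields}
\subjclass[2020]{Primary: 11F41, Secondary: 11F30, 11F66}

\begin{abstract}
  Conjectures of Maeda type predict that Galois orbits of newforms are
  about as large as the spaces containing them. We prove that almost
  all orbits are at least as large as a power of the dimension, for
  Hilbert eigenforms of level one and fixed even non-parallel weight
  over a real quadratic field of discriminant $D$. There are about
  $D^{3/2}$ such forms. All but $O(D^\epsilon)$ of the non-CM ones have
  a coefficient field of degree at least $D^\delta$, so the number of
  their Galois orbits is $O(D^{3/2-\delta})$. Given a zero-free
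  half-plane for Dedekind zeta functions, the result extends to all
  totally real fields and levels. Under the same hypothesis we prove a
  finiteness theorem for representations of $\GL_m$ with coefficient
  field of bounded degree, in which the base field is allowed to vary.
\end{abstract}

\maketitle

\tableofcontents

\section*{Introduction}

According to Maeda's conjecture, the cuspidal eigenforms of level $1$
and a given weight are all Galois conjugate. Dieulefait, Pacetti and
Tsaknias \cite{DPT} described local invariants which separate Galois
orbits at higher level. They deduced a lower bound for the number of
non-CM orbits, asked whether it is an equality, and proposed to study
the same problem for Hilbert modular forms and for other groups (see
\cite{BDDMM} for forms with quadratic Nebentypus). The difficult half
of any such statement is the \emph{upper} bound for the number of
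orbits. To obtain it one has to show that coefficient fields are large.

Little is known in this direction. Serre \cite{Serre97} deduced from
the equidistribution of Hecke eigenvalues that newforms with
coefficient field of bounded degree have density zero as the level $N$
grows while staying prime to a fixed prime. His argument was extended
to other groups and base fields in \cite{ST} and \cite{Binder}. Its
quantitative versions \cite{Royer,MS,BPR} produce an orbit of size
about $\log\log N$, in a space of dimension about $N$. Congruences give
a similar bound at many prime levels \cite{LS}, and an orbit of size
$\gg\log N$ for a positive proportion of them \cite{BM}. As far as we
know, the only unconditional lower bounds of polynomial size in the
literature come from the roots of unity imposed by a Nebentypus or a
local type, or from class numbers in the CM case.

In this article we prove a polynomial lower bound in a situation where
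none of these sources is available: the level is $1$, the central
character is trivial and the forms have no complex multiplication. Fix
even integers $k_1\ne k_2$, both at least $2$, and let $F$ be a real
quadratic field of discriminant $D$. The number of non-CM Hilbert
eigenforms $\pi$ over $F$ of weight $k=(k_1,k_2)$, level $1$ and
trivial central character has order of magnitude $D^{3/2}$. Let $K_\pi$
be the coefficient field of $\pi$ and let $\NCM(F,k,1)$ be the number
of Galois orbits. We show that for every $\epsilon>0$ there is
$\delta>0$ such that
\begin{equation}
  \label{eq:main}
  [K_\pi:\Q]\ge D^{\delta}\ \text{ for all but $O(D^\epsilon)$ forms $\pi$},
  \qquad\text{and}\qquad \NCM(F,k,1)\ll D^{3/2-\delta}.
\end{equation}
This is Corollary~\ref{cor:quadratic}. It is a special case of
Theorem~\ref{thm:main}, which treats totally real fields of any degree
and is uniform in the weight and the level. The mechanism is already
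visible in the smallest case.

\begin{example}
  Let $k=(2,4)$. An automorphism of $\Qbar$ which moves $\sqrt D$ sends
  $\pi$ to a form of weight $(4,2)$, so $K_\pi$ contains $F$. Suppose
  that $K_\pi=F$, and let $\pi'$ be the conjugate of $\pi$. The Hecke
  eigenvalue at $\p$ is $(x+y\sqrt D)/2$ with $x,y\in\Z$, and the
  Ramanujan bound for $\pi$ and $\pi'$ gives
  $|y|\sqrt D\le 4\,\Nm\p^{3/2}$. Hence the two different forms $\pi$
  and $\pi'$ have the same eigenvalue at every prime of norm less than
  $(D/16)^{1/3}$. One expects two forms to be distinguished by much
  smaller primes.
\end{example}

Section~\ref{sec:reflex} deals with the algebraic half of this
argument. As Shimura observed, $K_\pi$ contains the field of definition
of the weight. This subfield has bounded degree, so it says almost
nothing directly about the size of the orbit. We use instead that its
\emph{root discriminant} is large, a property inherited by $K_\pi$.

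In Section~\ref{sec:basis} we bound the root discriminant of $K_\pi$
from above by a power of its degree $d$, up to logarithms
(Proposition~\ref{prop:basis}). Discriminants of Hecke algebras are
usually estimated from the Sturm and Ramanujan bounds (see for instance
\cite[Lemma 3.8]{KMRX}), but the Sturm bound is itself a power of $D$
and is too large for our purpose. The point is that the eigenvalues at
primes of norm at most $(d\log D)^{O(1)}$ already span $K_\pi$ as a
vector space, provided that the Rankin--Selberg $L$-functions of the
pairs of conjugates of $\pi$ have no zeros near $\re s=1$. Comparing
the two estimates forces $d$ to be large.

Section~\ref{sec:orbits} shows that this condition on zeros holds for
almost all forms, and contains the proof of \eqref{eq:main}. Replacing
the Riemann hypothesis by a density theorem, in order to distinguish
forms by few eigenvalues, is an idea of Linnik which Duke and Kowalski
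\cite{DK} carried over to automorphic forms. The abelian factors of the
Rankin--Selberg $L$-functions are shared by many forms and cannot be
discarded in this way. In the setting of \eqref{eq:main} they are
Dirichlet $L$-functions, and we use the zero-free half-plane
$\re s>7/8$ proved in the recent preprint \cite{OpenAI}. A zero-free
half-plane over all number fields has been announced in \cite{Liu}.
Wherever we need it, we state it as a hypothesis.

Section~\ref{sec:every} gives a logarithmic bound which has no
exceptions and holds for regular algebraic representations of $\GL_m$
(Theorem~\ref{thm:every}). It implies a finiteness statement in which
the base field varies (Corollary~\ref{cor:finite}).

We do not settle the question of \cite{DPT}. Our exponent $\delta$ is
far from the expected one, and the method says nothing about parallel
weights, and in particular nothing about $F=\Q$. These limitations are
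discussed in the last section.

\section{The reflex field of a weight}
\label{sec:reflex}

Let $\Qbar$ be the algebraic closure of $\Q$ in $\C$ and let
$G_\Q=\Gal(\Qbar/\Q)$. For a number field $L$, we write $\Sigma_L$ for
the set of its embeddings into $\Qbar$, $D_L$ for the absolute value of
its discriminant, and $\rd(L)=D_L^{1/[L:\Q]}$ for its root
discriminant. Recall that
\begin{equation}
  \label{eq:rd}
  \rd(L)\le\rd(LL')\le\rd(L)\rd(L')
\end{equation}
for any two number fields $L,L'\subset\Qbar$.

\begin{lemma}
  \label{lemma:hadamard}
  Suppose that a number field $L$ of degree $d$ is spanned over $\Q$ by
  algebraic integers all of whose conjugates have absolute value at
  most $H$. Then $\rd(L)\le dH^2$.
\end{lemma}

\begin{proof}
  Choose a basis $x_1,\dots,x_d$ among these integers. Then
  $\det(\sigma(x_i))^2$ is a non-zero multiple of $D_L$. By Hadamard's
  inequality its absolute value is at most $(dH^2)^d$.
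\end{proof}

Let $F$ be a number field of degree $n\ge2$. For the moment a
\emph{weight} is any function $k=(k_\tau)$ on $\Sigma_F$. The group
$G_\Q$ acts on weights by $(\sigma k)_\tau=k_{\sigma^{-1}\tau}$. Write
$\tau\sim\tau'$ if $(\sigma k)_\tau=(\sigma k)_{\tau'}$ for all
$\sigma\in G_\Q$. This equivalence relation is stable under $G_\Q$, so
its classes are the fibres of the restriction map
$\Sigma_F\to\Sigma_{F_k}$ for a unique subfield $F_k\subset F$.

\begin{dfn}
  The \emph{reflex field} $E_k\subset\Qbar$ is the fixed field of the
  stabilizer of $k$. The weight $k$ is \emph{primitive} if $F_k=F$.
\end{dfn}

A weight is parallel (that is, constant) exactly when $F_k=\Q$. If $n$
is prime, every non-parallel weight is therefore primitive. For any
$F$, a weight with pairwise distinct entries is primitive.

\begin{lemma}
  \label{lemma:reflex}
  We have $[E_k:\Q]\le n!$ and
  $\rd(F_k)^{1/(n-1)}\le\rd(E_k)\le D_F$. In particular,
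  $\rd(E_k)\ge D_F^{1/(n(n-1))}$ if $k$ is primitive.
\end{lemma}

\begin{proof}
  The field $E_k$ lies in the compositum of the $n$ conjugates of $F$.
  Together with \eqref{eq:rd}, this gives both upper bounds.

  The conjugates of $k$, seen as functions on $\Sigma_{F_k}$, separate
  points. We choose them one at a time, so that each strictly refines
  the partition defined by the previous ones. This gives $r\le n-1$
  conjugates $\sigma_1k,\dots,\sigma_rk$ which already separate points.
  An element of $G_\Q$ fixing these $r$ functions acts trivially on
  $\Sigma_{F_k}$. Hence the compositum of the fields $\sigma_i(E_k)$
  contains a copy of $F_k$, and \eqref{eq:rd} gives
  $\rd(F_k)\le\rd(E_k)^{n-1}$.
\end{proof}

\subsection{Hilbert newforms}
From now until Section~\ref{sec:every}, the field $F$ is totally real,
$\n$ is a non-zero integral ideal of $F$, and the $k_\tau$ are positive
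even integers. Put
\[
  k_0=\max_\tau k_\tau,\qquad Q=k_0\,D_F\,\Nm\n .
\]
A \emph{newform} of weight $k$ and level $\n$ is a cuspidal automorphic
representation $\pi$ of $\GL_2(\A_F)$, with trivial central character
and conductor $\n$, whose component at $\tau$ is the discrete series of
weight $k_\tau$. It is \emph{non-CM} if it is not isomorphic to any of
its twists by a non-trivial character. We denote by $\Ss(F,k,\n)$ the
finite set of non-CM newforms.

For $\p\nmid\n$ let $\lambda_\pi(\p)$ be the trace of the Satake
parameter of $\pi_\p$, and let
\[
  a_\pi(\p)=\Nm\p^{(k_0-1)/2}\lambda_\pi(\p),\qquad
  K_\pi=\Q\bigl(a_\pi(\p):\p\nmid\n\bigr).
\]

\begin{thm}[Shimura {\cite[\S2]{Shimura}}, Blasius \cite{Blasius}]
  \label{thm:known}
  Let $\pi$ be a newform of weight $k$ and level $\n$.
  \begin{enumerate}
  \item The $a_\pi(\p)$ are algebraic integers and $K_\pi$ is a number
    field.
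  \item For each $\sigma\in G_\Q$ there is a newform $\pi^\sigma$ of
    weight $\sigma k$ and level $\n$ such that
    $a_{\pi^\sigma}(\p)=\sigma(a_\pi(\p))$ for all $\p\nmid\n$.
  \item Every local component of $\pi$ is tempered. In particular
    $|\lambda_\pi(\p)|\le2$.
  \end{enumerate}
\end{thm}

By strong multiplicity one, $\pi^\sigma\simeq\pi^{\sigma'}$ if and only
if $\sigma$ and $\sigma'$ agree on $K_\pi$. The conjugates of $\pi$ are
thus indexed by $\Sigma_{K_\pi}$, and they are non-CM if $\pi$ is. An
automorphism fixing $\pi$ fixes its weight, so
\begin{equation}
  \label{eq:contains}
  E_k\subset K_\pi\qquad\text{and}\qquad\rd(E_k)\le\rd(K_\pi).
\end{equation}
The group $\Gal(\Qbar/E_k)$ acts on $\Ss(F,k,\n)$, and the orbit of
$\pi$ has $[K_\pi:E_k]$ elements. Following the notation of \cite{DPT},
we write $\NCM(F,k,\n)$ for the number of orbits.

\section{Small bases of coefficient fields}
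\label{sec:basis}

For $0<\eta\le1/2$ consider the region
\[
  R_\eta=\{s\in\C:\ \re s>1-\eta,\ |\im s|\le Q\}.
\]
Fix once and for all a smooth function $\phi\ge0$, supported in
$[1/2,1]$ and with integral $1$. Its Mellin transform
$\hat\phi(s)=\int\phi(x)x^{s-1}dx$ is entire, satisfies
$\hat\phi(1)=1$, and is $O((1+|s|)^{-2})$ for $-1\le\re s\le2$.

\begin{lemma}
  \label{lemma:explicit}
  There is a constant $C_0\ge2$, depending only on $n$, with the
  following property. Let $\pi_1,\pi_2$ be newforms of level $\n$ whose
  weights are conjugates of $k$, and suppose that
  $L(s,\pi_1\times\pi_2)$ has no zero in $R_\eta$. Put $\Delta=1$ if
  $\pi_1\simeq\pi_2$, and $\Delta=0$ otherwise. Then for
  $1\le X^\eta\le Q$,
  \[
    \Bigl|\sum_{\p\nmid\n}\lambda_{\pi_1}(\p)\lambda_{\pi_2}(\p)\,
    \phi\Bigl(\frac{\Nm\p}{X}\Bigr)\log\Nm\p-\Delta X\Bigr|
    \le C_0X^{1-\eta}\log Q.
  \]
\end{lemma}

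\begin{proof}
  This is the usual explicit formula (see \cite[Chapter 5]{IK}); we
  only need to keep track of the uniformity. All implied constants
  depend only on $n$.

  Both representations are self-dual. Hence the completion of
  $L(s)=L(s,\pi_1\times\pi_2)$ has poles of order $\Delta$ at $s=0,1$
  and is holomorphic elsewhere. Its conductor is at most
  $(D_F\Nm\n)^4$ by \cite{BH}. Its gamma factor is a product of $2n$
  functions $\Gamma_\C(s+j)$, with integers $0\le j<k_0$. Write
  $-L'/L(s)=\sum\Lambda(\mathfrak a)\Nm\mathfrak a^{-s}$, the sum being
  over prime powers. Temperedness gives
  $|\Lambda(\p^j)|\le4\log\Nm\p$. It follows in the standard way that
  $|L'/L(-\frac12+it)|$, and also the number of non-trivial zeros
  $\rho$ with $|\im\rho-t|\le1$, are $O(\log(Q(|t|+2)))$. Mellin
  inversion and a shift of the contour to $\re s=-1/2$ give
  \[
    \sum_{\mathfrak a}\Lambda(\mathfrak a)\,
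    \phi\Bigl(\frac{\Nm\mathfrak a}{X}\Bigr)
    =\Delta X-\sum_\rho\hat\phi(\rho)X^\rho+O(\log Q).
  \]
  The zeros with $|\im\rho|\le Q$ have real part at most $1-\eta$, and
  contribute $O(X^{1-\eta}\log Q)$. The others contribute
  $O(XQ^{-1}\log Q)$, which is no larger because $X^\eta\le Q$.

  On the left, the powers $\p^j$ with $j\ge2$ contribute $O(X^{1/2})$,
  and the primes dividing $\n$ contribute $O(\log Q)$. For the
  remaining primes,
  $\Lambda(\p)=\lambda_{\pi_1}(\p)\lambda_{\pi_2}(\p)\log\Nm\p$.
\end{proof}

\begin{dfn}
  A newform $\pi$ is \emph{$\eta$-good} if $L(s,\pi_1\times\pi_2)$ has
  no zero in $R_\eta$ for every pair $\pi_1,\pi_2$ of Galois conjugates
  of $\pi$, equal or not.
\end{dfn}

\begin{prop}
  \label{prop:basis}
  Let $\pi$ be an $\eta$-good newform of weight $k$ and level $\n$. Put
  $d=[K_\pi:\Q]$ and $X=(2C_0\,d\log Q)^{1/\eta}$, and suppose that
  $X^\eta\le Q$. Then the eigenvalues $a_\pi(\p)$ with $\p\nmid\n$ and
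  $\Nm\p\le X$ span $K_\pi$ as a $\Q$-vector space, and
  \[
    \rd(K_\pi)\le(2C_0\,d\log Q)^{k_0/\eta}.
  \]
\end{prop}

\begin{proof}
  Consider the matrix $A=(\lambda_{\pi^\sigma}(\p))$, with rows indexed
  by the $d$ embeddings $\sigma$ of $K_\pi$ and columns indexed by the
  primes $\p\nmid\n$ of norm at most $X$. Let $W$ be the diagonal
  matrix with entries $\phi(\Nm\p/X)\log\Nm\p$. The forms $\pi^\sigma$
  are pairwise non-isomorphic. By Lemma~\ref{lemma:explicit}, every
  entry of $AWA^t-X\cdot\mathrm{Id}$ has absolute value at most
  \[
    C_0X^{1-\eta}\log Q=\frac X{2d}.
  \]
  So this $d\times d$ matrix has operator norm at most $X/2$. Therefore
  $AWA^t$ is invertible and $A$ has rank $d$.

  Multiplying the column of $\p$ by $\Nm\p^{(k_0-1)/2}$ turns $A$ into
  the matrix $(\sigma(a_\pi(\p)))$. Any $d$ independent columns of the
  latter correspond to $d$ elements of $K_\pi$ which are linearly
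  independent over $\Q$. This proves the first assertion.

  By Theorem~\ref{thm:known}, these elements are algebraic integers
  whose conjugates have absolute value at most $2X^{(k_0-1)/2}$. Since
  $X\ge4d$, Lemma~\ref{lemma:hadamard} gives
  $\rd(K_\pi)\le4dX^{k_0-1}\le X^{k_0}$.
\end{proof}

\begin{remark}
  It is essential that the small eigenvalues span $K_\pi$ linearly. If
  we only knew that they generate it as a field, we would have to use
  monomials of degree up to $d$. The bound for $\rd(K_\pi)$ would then
  be exponential in $d$.
\end{remark}

\section{The size of Galois orbits}
\label{sec:orbits}

Fix $1/2\le B<1$. We consider the following condition on the pair
$(F,\n)$.

\begin{itemize}
\item[$(\mathrm H_B)$] If $\chi$ is a Hecke character of $F$ with
  $\chi^2=1$, unramified at all primes $\p\nmid\n$, then
  $L(s,\chi)\ne0$ for $\re s>B$.
\end{itemize}

\begin{lemma}
  \label{lemma:genus}
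  If $F$ is real quadratic and $\n=(1)$, then $(\mathrm H_{7/8})$
  holds.
\end{lemma}

\begin{proof}
  The characters in question are the genus characters of $F$, so each
  $L(s,\chi)$ is a product of two Dirichlet $L$-functions. By
  \cite{OpenAI}, no Dirichlet $L$-function vanishes for $\re s>7/8$.
\end{proof}

For the non-abelian factors we use the following form of the zero
density theorem of Brumley, Thorner and Zaman \cite{BTZ,TZ}, which we
need only for $m=3,4$. The analytic conductor of a representation of
$\GL_m(\A_F)$ is understood to include the factor $D_F^m$.

\begin{thm}
  \label{thm:density}
  For all $m,n\ge1$ there is $c=c(m,n)$ with the following property.
  Let $F$ be a number field of degree $n$, let $Y,T\ge2$ and let
  $0<\eta\le1/2$. Consider the cuspidal automorphic representations
  $\Pi$ of $\GL_m(\A_F)$ with central character of finite order and
  analytic conductor at most $Y$. The number of those for which
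  $L(s,\Pi)$ has a zero with $\re s>1-\eta$ and $|\im s|\le T$ is
  $O_{m,n,\eta}((YT)^{c\eta})$.
\end{thm}

We also need the following facts about two non-CM newforms $\pi_1$ and
$\pi_2$.
\begin{enumerate}
\item[(a)] The adjoint lift $\Ad\pi_1$ is a cuspidal representation of
  $\GL_3(\A_F)$ with trivial central character. If
  $\pi_2\simeq\pi_1\otimes\chi$, then
  $L(s,\pi_1\times\pi_2)=L(s,\chi)L(s,\Ad\pi_1\otimes\chi)$, and the
  $\varepsilon$-factors decompose in the same way \cite{GJ}.
\item[(b)] If $\pi_2$ is not a twist of $\pi_1$, there is a cuspidal
  representation $\pi_1\boxtimes\pi_2$ of $\GL_4(\A_F)$ with the same
  local $L$- and $\varepsilon$-factors as $\pi_1\times\pi_2$
  \cite[Theorem M]{Ram}.
\item[(c)] If $\Ad\pi_1\simeq\Ad\pi_2$, then $\pi_2$ is a twist of
  $\pi_1$ \cite[Theorem 4.1.2]{Ram}.
\end{enumerate}
If $\pi_1$ and $\pi_2\simeq\pi_1\otimes\chi$ are both newforms of level
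$\n$, then $\chi^2=1$, because the central characters are trivial.
Moreover $\chi$ is unramified at all $\p\nmid\n$. By a \emph{twist
class} we mean an equivalence class of newforms of level $\n$ under
such twists. The group $G_\Q$ permutes the twist classes.

\begin{lemma}
  \label{lemma:bad}
  There is $c_1=c_1(n)$ such that the following holds. Assume
  $(\mathrm H_B)$, and let $0<\eta\le1-B$. Then the forms
  $\pi\in\Ss(F,k,\n)$ which are not $\eta$-good and satisfy
  $[K_\pi:\Q]\le Q^\eta$ lie in $O_{n,\eta}(Q^{c_1\eta})$ twist
  classes.
\end{lemma}

\begin{proof}
  Let $\pi$ be such a form. Choose conjugates $\pi_1,\pi_2$ of $\pi$
  for which $L(s,\pi_1\times\pi_2)$ has a zero in $R_\eta$. We attach
  to them a cuspidal representation $\Pi$ such that $L(s,\Pi)$ has a
  zero in $R_\eta$.

  \smallskip
  \noindent$\bullet$ \textbf{If $\pi_2\simeq\pi_1\otimes\chi$,} let
  $\Pi=\Ad\pi_1\otimes\chi$. By $(\mathrm H_B)$ the factor $L(s,\chi)$
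  has no zero in $R_\eta$, so $L(s,\Pi)$ has one. The central character
  of $\Pi$ is $\chi^3=\chi$. Hence $\Pi$ determines $\chi$, and then
  $\Ad\pi_1$.

  \smallskip
  \noindent$\bullet$ \textbf{Otherwise} let $\Pi=\pi_1\boxtimes\pi_2$,
  which has trivial central character. At $\p\nmid\n$, the exterior
  square of the Satake parameter of $\Pi$ is the Satake parameter of
  the isobaric sum $\Ad\pi_1\boxplus\Ad\pi_2$. The cuspidal summands of
  an isobaric sum are determined by almost all of its Satake parameters
  \cite{JS}. Hence $\Pi$ leaves at most two possibilities for
  $\Ad\pi_1$.

  \smallskip
  In both cases the analytic conductor of $\Pi$ is at most
  $Q^{O_n(1)}$, by the description of the conductor and gamma factor in
  the proof of Lemma~\ref{lemma:explicit}. By Theorem~\ref{thm:density}
  with $T=Q$, there are $O_{n,\eta}(Q^{c_2\eta})$ possibilities for
  $\Pi$, where $c_2$ depends only on $n$. By (c), each of them leaves
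  at most two possibilities for the twist class of $\pi_1$.

  Finally, the twist class of $\pi$ lies in the $G_\Q$-orbit of that of
  $\pi_1$. This orbit has at most $[K_\pi:\Q]\le Q^\eta$ elements, so
  we can take $c_1=c_2+1$.
\end{proof}

We can now prove the main result.

\begin{thm}
  \label{thm:main}
  Let $n\ge2$, $1/2\le B<1$ and $\epsilon>0$. There are constants
  $\eta>0$ and $C>0$, depending only on $n$, $B$ and $\epsilon$, with
  the following property. Let $F$ be a totally real field of degree $n$
  and let $\n$ be a level for which $(\mathrm H_B)$ holds. Then for
  every even weight $k$, all forms $\pi\in\Ss(F,k,\n)$ outside at most
  $CQ^\epsilon$ twist classes satisfy
  \begin{equation}
    \label{eq:degree}
    [K_\pi:\Q]\ \ge\ \frac{\rd(E_k)^{\eta/k_0}}{C\log Q}.
  \end{equation}
  If $k$ is primitive, the numerator is at least
  $D_F^{\eta/(n(n-1)k_0)}$.
\end{thm}

\begin{proof}
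  Take $\eta=\min(1-B,\epsilon/c_1)$, and discard the twist classes
  given by Lemma~\ref{lemma:bad}. Choose $C\ge2C_0$ so that their
  number is at most $CQ^\epsilon$. Let $\pi$ be one of the remaining
  forms and put $d=[K_\pi:\Q]$.

  By Lemma~\ref{lemma:reflex} we have $\rd(E_k)\le Q$. So
  \eqref{eq:degree} is clear if $d>Q^\eta$ or if $2C_0\,d\log Q>Q$. In
  the remaining case $\pi$ is $\eta$-good and
  Proposition~\ref{prop:basis} applies. Together with
  \eqref{eq:contains} it gives
  \[
    \rd(E_k)\le\rd(K_\pi)\le(2C_0\,d\log Q)^{k_0/\eta},
  \]
  which implies \eqref{eq:degree}. The last assertion is
  Lemma~\ref{lemma:reflex}.
\end{proof}

Let $h_2(F)$ be the order of the $2$-torsion subgroup of the class
group of $F$.

\begin{cor}
  \label{cor:orbits}
  Under the assumptions of Theorem~\ref{thm:main},
  \[
    \NCM(F,k,\n)\ \ll_{n,B,\epsilon}\
    \frac{\log Q}{\rd(E_k)^{\eta/k_0}}\,\#\Ss(F,k,\n)
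    +h_2(F)\,Q^{2\epsilon}.
  \]
\end{cor}

\begin{proof}
  The orbit of $\pi$ has $[K_\pi:E_k]\ge[K_\pi:\Q]/n!$ elements, so the
  first term bounds the number of orbits satisfying \eqref{eq:degree}.
  Let $\omega(\n)$ be the number of primes dividing $\n$. By class
  field theory there are $O_n(h_2(F)2^{\omega(\n)})$ quadratic
  characters unramified at all $\p\nmid\n$, and
  $2^{\omega(\n)}\ll_{n,\epsilon}Q^\epsilon$. Hence the second term
  bounds the number of forms in the discarded twist classes.
\end{proof}

Now let $F$ be real quadratic of discriminant $D$, and fix an even
weight $k=(k_1,k_2)$ with $k_1\ne k_2$. The trace formula of Eichler
and Shimizu (see \cite{Shimizu}) gives
\begin{equation}
  \label{eq:dimension}
  \#\Ss(F,k,1)=\tfrac12\zeta_F(-1)(k_1-1)(k_2-1)
  +O_{k,\epsilon}(D^{1/2+\epsilon}),
\end{equation}
where the error term accounts for the elliptic terms and the CM forms.
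Here $\zeta_F(-1)=D^{3/2}\zeta_F(2)/(4\pi^4)$ has order of magnitude
$D^{3/2}$.

\begin{cor}
  \label{cor:quadratic}
  For every $\epsilon>0$ there is $\delta=\delta(k,\epsilon)>0$ such
  that, for every real quadratic field $F$ of discriminant $D$, all but
  $O_{k,\epsilon}(D^\epsilon)$ forms $\pi\in\Ss(F,k,1)$ satisfy
  $[K_\pi:\Q]\ge D^\delta$. Moreover,
  $\NCM(F,k,1)\ll_{k,\epsilon}D^{3/2-\delta}$.
\end{cor}

\begin{proof}
  We may assume that $\epsilon\le1$ and that $D$ is large. By
  Lemma~\ref{lemma:genus}, Theorem~\ref{thm:main} applies with $B=7/8$
  and with $\epsilon/2$ in place of $\epsilon$. Here $E_k\simeq F$, so
  $\rd(E_k)=D^{1/2}$. For large $D$, the right hand side of
  \eqref{eq:degree} then exceeds $D^\delta$ with $\delta=\eta/(3k_0)$.
  There are $O_\epsilon(D^{\epsilon/2})$ genus characters, so the
  discarded twist classes contain $O_{k,\epsilon}(D^\epsilon)$ forms.
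  Every other form lies in an orbit with at least $D^\delta/2$
  elements, and the last assertion follows from \eqref{eq:dimension}.
\end{proof}

\begin{remark}
  Under the Riemann hypothesis for Rankin--Selberg $L$-functions, every
  newform is $\frac12$-good. Then \eqref{eq:degree} holds with
  $\eta=1/2$ and without exceptions.
\end{remark}

\section{A bound for every form}
\label{sec:every}

Theorem~\ref{thm:main} allows a few forms to have small coefficient
fields. In this section we use Galois representations to prove a
weaker bound for all forms. The argument works equally well for
$\GL_m$. We make the following hypothesis, which implies
$(\mathrm H_B)$ for all pairs $(F,\n)$; see \cite{Liu} for an announced
proof.

\begin{itemize}
\item[$(\mathrm Z_B)$] No Dedekind zeta function vanishes for
  $\re s>B$, where $1/2\le B<1$ is fixed.
\end{itemize}

Let $F$ be a totally real or CM field of degree $n\ge2$. Let $\pi$ be a
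regular algebraic cuspidal representation of $\GL_m(\A_F)$ of conductor
$\n$. It contributes to cohomology with coefficients in an algebraic
representation of highest weight $\mu=(\mu_\tau)\in(\Z^m)^{\Sigma_F}$,
which we call the weight of $\pi$. Put $w=\max|\mu_{\tau,i}|$. For
$\p\nmid\n$, let $t_\pi(\p)$ be the eigenvalue of the Hecke operator
given by the double coset of $\mathrm{diag}(\varpi_\p,1,\dots,1)$,
where $\varpi_\p$ is a uniformizer. We use the following standard
facts.

\begin{enumerate}
\item[(i)] The field of rationality $K_\pi$ of the finite part of $\pi$
  is a number field containing the $t_\pi(\p)$. For each
  $\sigma\in G_\Q$ the conjugate $\pi^\sigma$ is regular algebraic and
  cuspidal, of conductor $\n$ and weight $\sigma\mu$
  \cite[Th\'eor\`eme 3.13]{Clozel}. In particular
  $E_\mu\subset K_\pi$.
\item[(ii)] The number $\Nm\p^{w}t_\pi(\p)$ is an algebraic integer,
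  because the Hecke operator multiplied by $\Nm\p^w$ preserves integral
  cohomology. Its conjugates have absolute value at most
  $m\,\Nm\p^{m+2w}$. Indeed, $\pi^\sigma\otimes|\det|^s$ is unitary for
  some $|s|\le w$, and the Satake parameters of a unitary cuspidal
  representation have absolute value at most $\Nm\p^{1/2}$ \cite{JS}.
\item[(iii)] Fix an isomorphism $\C\simeq\Qbar_2$ and put
  $M=2D_F\Nm\n$. There is a continuous representation
  $r_\pi:\Gal(\overline F/F)\to\GL_m(\Qbar_2)$, unramified at all
  $\p\nmid M$, such that the eigenvalues of $r_\pi(\Frob_\p)$ are the
  Satake parameters of $\pi_\p$ multiplied by $\Nm\p^{(m-1)/2}$
  \cite{HLTT,Scholze}. In particular
  $\tr r_\pi(\Frob_\p)=t_\pi(\p)$.
\end{enumerate}

The next lemma is the effective Chebotarev theorem of Lagarias and
Odlyzko \cite{LO}, with $(\mathrm Z_B)$ in place of the Riemann
hypothesis.

\begin{lemma}
  \label{lemma:chebotarev}
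  Assume $(\mathrm Z_B)$. Let $L/F$ be a Galois extension unramified at
  all $\p\nmid M$, and put $N=[L:\Q]$. Then every conjugacy class of
  $\Gal(L/F)$ is the Frobenius class of some prime $\p\nmid M$ with
  $\Nm\p\ll_B(N^2\log M)^{1/(1-B)}$.
\end{lemma}

\begin{proof}
  The field $L$ is unramified over $\Q$ outside $M$. Hensel's bound for
  the different gives $\log D_L\ll N^2\log M$ (see
  \cite[\S1]{Serre81}).

  Let $g\in\Gal(L/F)$ and let $L'$ be its fixed field. We have
  $\zeta_L(s)=\prod_\chi L(s,\chi)$, where $\chi$ runs over the
  characters of the cyclic group $\Gal(L/L')$. None of the factors
  vanishes for $\re s>B$. Together they have
  $O(\log D_L+N\log(|t|+2))$ non-trivial zeros with
  $|\im\rho-t|\le1$. For $X\ge1$ the explicit formula therefore gives
  \[
    \sum_\chi\overline{\chi(g)}\sum_{\mathfrak P,\,j\ge1}
    \chi(\mathfrak P)^j\,
    \phi\Bigl(\frac{\Nm\mathfrak P^j}{X}\Bigr)\log\Nm\mathfrak P
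    =X+O(X^BN^2\log M),
  \]
  where $\mathfrak P$ runs over the primes of $L'$. The terms in which
  $\Nm\mathfrak P^j$ is not a prime number, or is a prime dividing $M$,
  contribute $O(NX^{1/2}+N\log M)$. By orthogonality, the other terms
  cancel unless $\mathfrak P$ has Frobenius $g$.

  Take $X^{1-B}$ to be a large multiple of $N^2\log M$. Then there is a
  prime $\mathfrak P\nmid M$ of degree one and norm at most $X$ whose
  Frobenius is $g$. The prime of $F$ below it has the same norm, and
  its Frobenius class contains $g$.
\end{proof}

\begin{thm}
  \label{thm:every}
  Assume $(\mathrm Z_B)$. For every $F$ and $\pi$ as above,
  \[
    \log\rd(E_\mu)\ \ll_{m,n,B}\
    (w+1)\bigl([K_\pi:\Q]+\log\log(3D_F\Nm\n)\bigr).
  \]
\end{thm}

\begin{proof}
  Write $K=K_\pi$, $E=E_\mu$ and $d=[K:\Q]$. We may assume that
  $E\ne\Q$. All implied constants depend only on $m$, $n$ and $B$. Put
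  $y_\p=\Tr_{K/E}\,t_\pi(\p)$ and $U=d+\log\log(3D_F\Nm\n)$.

  \medskip
  \noindent\textbf{Claim:} for any two embeddings
  $\iota_1\ne\iota_2$ of $E$, there is a prime $\p\nmid M$ with
  $\iota_1(y_\p)\ne\iota_2(y_\p)$ and $\log\Nm\p\ll U$.

  \smallskip
  We adapt the argument of Faltings \cite[proof of Satz 5]{Faltings}.
  Let $G$ be the Galois group of the maximal extension of $F$
  unramified at all $\p\nmid M$. Consider the continuous class function
  \[
    \theta=\sum_{\sigma|_E=\iota_1}\tr r_{\pi^\sigma}
    -\sum_{\sigma|_E=\iota_2}\tr r_{\pi^\sigma}
  \]
  on $G$, where $\sigma$ runs over $\Sigma_K$. Then
  $\theta(\Frob_\p)=\iota_1(y_\p)-\iota_2(y_\p)$ lies in the Galois
  closure of $F$. By the density of Frobenius elements, $\theta$ takes
  values in an extension $\mathcal E$ of $\Q_2$ of degree at most $n!$.
  Its residue field has $q\le2^{n!}$ elements.

  The function $\theta$ is not zero. Otherwise the two direct sums of
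  Galois representations would have the same characteristic
  polynomials, and the two isobaric sums of the $\pi^\sigma$ would have
  the same Satake parameters at all $\p\nmid M$. By \cite{JS} they
  would have the same cuspidal summands. This is impossible, because
  the weight $\sigma\mu$ of $\pi^\sigma$ determines $\sigma|_E$.

  Multiply $\theta$ by an element of $\mathcal E^\times$ so that it
  becomes integral and has non-zero reduction $\bar\theta$. The left
  translates of $\theta$ are linear combinations of at most $m^2d$
  matrix coefficients. So any $m^2d+1$ of them satisfy a linear
  relation over $\mathcal E$, which we can scale to have integral
  coefficients, one of them a unit. Hence the translates of
  $\bar\theta$ span a space of dimension at most $m^2d$ over the
  residue field, and there are at most $q^{m^2d}$ of them.

  The stabilizer of $\bar\theta$ under translation is thus a closed
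  subgroup of index at most $q^{m^2d}$. It is normal, since
  $\bar\theta$ is a class function. Therefore $\bar\theta$ factors
  through $\Gal(L/F)$ for a Galois extension $L/F$, unramified at all
  $\p\nmid M$, with $\log[L:\Q]\ll d$. The Claim follows by applying
  Lemma~\ref{lemma:chebotarev} to a class on which $\bar\theta$ does
  not vanish.

  \medskip
  Let $e=[E:\Q]\le n!$, and choose one prime as in the Claim for each
  pair of embeddings. The corresponding elements $\Nm\p^{w}y_\p$
  separate the embeddings of $E$, so they generate $E$ as a field.
  There are fewer than $e^2$ of them. By (ii) they are algebraic
  integers whose conjugates are bounded by some $H\ge2$ with
  $\log H\ll(w+1)U$. The monomials in these elements with all exponents
  less than $e$ span $E$ over $\Q$. Lemma~\ref{lemma:hadamard} now
  gives $\rd(E)\le eH^{2e^3}$.
\end{proof}

In particular, under $(\mathrm Z_B)$ even the exceptional forms of
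Corollary~\ref{cor:quadratic} satisfy $[K_\pi:\Q]\gg_k\log D$.

\begin{cor}
  \label{cor:finite}
  Assume $(\mathrm Z_B)$, and fix $m\ge1$, $n\ge2$, $w_0$ and $d_0$.
  There are only finitely many pairs $(F,\pi)$, up to isomorphism, such
  that:
  \begin{enumerate}
  \item $F$ is a totally real or CM field of degree $n$;
  \item $\pi$ is a regular algebraic cuspidal representation of
    $\GL_m(\A_F)$, unramified at all finite places, whose weight is
    primitive and has $w\le w_0$;
  \item $[K_\pi:\Q]\le d_0$.
  \end{enumerate}
\end{cor}

\begin{proof}
  Lemma~\ref{lemma:reflex} and Theorem~\ref{thm:every} give
  $\log D_F\ll1+\log\log(3D_F)$, so $D_F$ is bounded. By Hermite's
  theorem only finitely many fields occur. Over each of them there are
  finitely many weights with $w\le w_0$, and finitely many unramified
  cuspidal representations of each weight.
\end{proof}

\begin{remark}
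  The condition on the weight cannot be dropped. The base change of
  Ramanujan's cusp form of weight $12$ to any real quadratic field has
  level $1$, weight $(12,12)$ and rational coefficients.

  For $m=1$ and $F$ imaginary quadratic, playing a small split prime
  against the size of the non-rational integers of $F$ is the classical
  argument of Boyd--Kisilevsky \cite{BK} and Weinberger
  \cite{Weinberger} on exponents of class groups. Our two theorems may
  be seen as non-abelian versions of it.
\end{remark}

\section{Possible generalizations}

The proof of Theorem~\ref{thm:main} uses that the group is $\GL_2$ in
two essential places. One is the Ramanujan bound. The other is the
automorphy of $\pi_1\boxtimes\pi_2$, which lets us apply a density
theorem to \emph{pairs} of forms. A density theorem for
$L(s,\pi_1\times\pi_2)$ with $\pi_1$ fixed would not be enough, since
it would allow each form to have a badly behaved conjugate. This is why
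our bound for $\GL_m$ is only logarithmic.

The case of parallel weight needs a new idea.
Proposition~\ref{prop:basis} and Lemma~\ref{lemma:bad} remain true
there, but the reflex field is $\Q$, and we know of no substitute for
the lower bound in \eqref{eq:contains}. The same obstacle appears for
the classical newforms on $\Gamma_0(N)$ studied in \cite{DPT}. Also,
\eqref{eq:degree} becomes trivial once $k_0$ is larger than $\log D_F$,
so it gives no information when $F$ is fixed and the weight grows.

Finally, the philosophy of \cite{DPT} suggests that at level $1$ the
only invariants of a non-CM orbit of primitive weight come from the
class group. For real quadratic fields and trivial central character,
these should be controlled by genus theory. This leads us to ask
whether the exponent $3/2-\delta$ in Corollary~\ref{cor:quadratic} can
be made arbitrarily small.

\begin{question}
  Let $k$ be a fixed even non-parallel weight. Is it true that
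  $\NCM(F,k,1)\ll_{k,\epsilon}D_F^{\epsilon}$ for all real quadratic
  fields $F$ and every $\epsilon>0$?
\end{question}

\end{document}
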